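# Decoupling without loss, and uniform $L^p$ bounds for Schrödinger waves and eigenfunctions on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $\ell^2$ decoupling for the sphere in $\mathbb R^n$, $n\ge3$, with a constant independent of the scale, for $2\le p<2(n-1)/(n-2)$. It follows that the Schrödinger flow on any flat torus of dimension $d\ge2$ maps $L^2$ to $L^p_{t,x}$, locally in time, for $p<2d/(d-1)$. For $d=2$ this is the full range conjectured by Bourgain in 1993. We also obtain eigenvalue-independent $L^p$ bounds, with $p>2$, for toral eigenfunctions in every dimension. Together with a criterion of Burq and Zhu, the results prove their conjecture on observability from sets of positive measure.

## 1. Introduction

### 1.1. The problem and previous results

Aïssiou, Jakobson and Macià [AJM] proved that the space-time Fourier coefficients $b_u$ of $|e^{it\Delta}u|^2$ on $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ satisfy $\|b_u\|_{\ell^{d+1}}\le C\|u\|_2^2$. For $d=1$ this is the classical $L^4$ Strichartz estimate. For $d\ge2$ it gives no integrability of the density beyond $L^1$.

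The underlying problem is Bourgain's conjecture [B1] that
$$\|e^{it\Delta}u\|_{L^p(\mathbb T\times\mathbb T^d)}\le C\|u\|_{L^2(\mathbb T^d)},\qquad 2\le p<\tfrac{2(d+2)}d. \tag{1.1}$$
Its stationary counterpart [B2] is that Laplace eigenfunctions on $\mathbb T^n$ satisfy
$$\|\phi\|_p\le C\|\phi\|_2,\qquad 2\le p<\tfrac{2n}{n-2},\tag{1.2}$$
uniformly in the eigenvalue. The best previous results are as follows.

* For $d=1$ and for $n=2$, the case $p\le4$ is classical (Cooke, Zygmund [Z]). Deng, Fan, Guo, Guo and Luo [DFGGL] recently proved (1.1) for $d=1$, and [P1] obtains (1.2) for $n=2$, $p<6$. See also [P2] on constant-loss decoupling for the parabola.
* For data of frequency at most $N$, Bourgain and Demeter [BD] proved (1.1) in all dimensions with a loss $N^\varepsilon$. Above the critical exponent the $\varepsilon$ can be removed [KV].
* For $d=2$ and $p=4$, Herr and Kwak [HK] found the sharp loss $(\log N)^{1/4}$. Wang and Xiong [WX] obtained $(\log N)^{1/2}$ on irrational rectangular tori.

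To my knowledge, (1.1) was not known for any $p>2$ when $d\ge2$, nor (1.2) for any $p>2$ when $n\ge3$. Even uniform integrability of the densities is posed as an open problem in [BZ].

### 1.2. New results

For $\zeta\in S^{n-1}$ put
$$\Theta_\delta(\zeta)=\{\lambda\in\mathbb R^n:\ |\lambda-\zeta|\le\delta,\ \big||\lambda|-1\big|\le\delta^2\}.$$
The *spectrum* of a function is the support of its Fourier transform.

**Theorem 1.** *Let $n\ge3$, $2\le p<\frac{2(n-1)}{n-2}$ and $K\ge1$. There is $C=C(n,p,K)$ with the following property. If $0<\delta\le1$, $\Lambda\subset S^{n-1}$ is $\delta$-separated, and $f_\zeta$ are Schwartz functions with spectra in $\Theta_{K\delta}(\zeta)$, then*
$$\Big\|\sum_{\zeta\in\Lambda}f_\zeta\Big\|_{L^p(\mathbb R^n)}\le C\Big(\sum_{\zeta\in\Lambda}\|f_\zeta\|_{L^p(\mathbb R^n)}^2\Big)^{1/2}.\tag{1.3}$$

**Theorem 2.** *Let $M$ be any flat torus of dimension $d\ge2$, and let $2\le p<\frac{2d}{d-1}$. Then*
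$$\|e^{it\Delta}u\|_{L^p([0,1]\times M)}\le C_{M,p}\|u\|_{L^2(M)}.$$
*In particular, conjecture (1.1) is true for $d=2$.*

**Theorem 3.** *Let $n\ge3$ and $2\le p<\frac{2(n-1)}{n-2}$. Every Laplace eigenfunction on every flat $n$-torus, with normalized measure, satisfies $\|\phi\|_p\le C_{n,p}\|\phi\|_2$.*

The Hausdorff–Young inequality and weak compactness give the next statement at once. It improves the exponent $d+1$ of [AJM] and the exponent $n$ of [J, A].

**Corollary 4.**

1. *On $\mathbb T^d$, $d\ge2$, we have $\|b_u\|_{\ell^r}\le C\|u\|_2^2$ for every $r>d$. Every weak-$*$ limit of densities $|e^{it\Delta}u_j|^2$, with $(u_j)$ bounded in $L^2$, lies in $L^q(\mathbb T^{d+1})$ for all $q<\frac d{d-1}$.*
2. *On $\mathbb T^n$, $n\ge3$, the Fourier coefficients of $|\phi|^2$, for normalized eigenfunctions $\phi$, are uniformly bounded in $\ell^r$ for every $r>n-1$. Every quantum limit lies in $L^q$ for all $q<\frac{n-1}{n-2}$.*

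Burq and Zhu [BZ, Theorems 1.8 and 1.11] proved that the next statement, their Conjecture 1.1, holds if the family $\{|e^{it\Delta}u|^2:\|u\|_2=1\}$ is uniformly integrable on $\mathbb T^{d+1}$. Theorem 2 supplies this hypothesis for $d\ge2$. The case $d=1$ was known.

**Corollary 5.** *Let $d\ge1$, let $V\in L^\infty(\mathbb T^d)$ be real, and let $\Omega\subset\mathbb R\times\mathbb T^d$ have positive measure. Then $\|u\|_{L^2(\mathbb T^d)}\le C_{V,\Omega}\|e^{it(\Delta-V)}u\|_{L^2(\Omega)}$ for all $u\in L^2(\mathbb T^d)$.*

Theorem 2 fails at $p=4$ on $\mathbb T^2$ (see [HK]), so the range in Theorem 1 is sharp for $n=3$. I do not reach the full conjectured range in (1.1) for $d\ge3$, or in (1.2). The proof is by contradiction and does not give explicit constants.

### 1.3. Method

Suppose that the best constant $A$ in (1.3) is very large. We show that the overlap of $k$ pieces with linearly independent frequencies is $o(A)$, first for $k=n$ and then by downward induction on $k$. For $k=1$ this is absurd.

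At each step we take a near-extremizer and choose one scale from the distribution of its frequencies. At that scale we split it into a part lying on few slabs and a part that gives little mass to every slab. The two parts barely overlap, which contradicts extremality because $p>2$. The argument never iterates over scales, so no loss accumulates.

Several ideas come from elsewhere. The splitting is in the spirit of Lions's concentration-compactness [L], and the descent in $k$ follows the broad–narrow philosophy of Bourgain and Guth [BG]. Lemma 6 is a variant of the heat-flow monotonicity of Bennett, Carbery and Tao [BCT]; for related inequalities under divergence constraints see [S, P3]. Lemma 11 is a form of velocity averaging [GLPS] and of the high–low method [GMW, GMO].

## 2. Theorem 1 implies Theorems 2 and 3

Fix a Schwartz function $\psi$ with spectrum in the unit ball and $|\psi|\ge1$ on $B(0,3)$.

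*Theorem 3.* After a dilation, a nonconstant eigenfunction is a periodic sum $\phi=\sum a_\zeta e^{i\zeta\cdot x}$ over a finite subset of $S^{n-1}$. For small $\delta$, apply (1.3) to $a_\zeta e^{i\zeta\cdot x}\psi(\delta^2x)$. This gives
$$\delta^{2n}\int|\phi(x)|^p|\psi(\delta^2x)|^p\,dx\le C^p\|\psi\|_p^p\|a\|_2^p .$$
As $\delta\to0$, the left side tends to $\|\psi\|_p^p$ times the mean of $|\phi|^p$.

*Theorem 2.* By density, let $u=\sum a_\xi e^{i\xi\cdot x}$ be a finite sum over the dual lattice. Put $n=d+1$ and
$$\lambda_\xi=(\delta\xi,\ 1-\delta^2|\xi|^2/2),\qquad\text{so that}\quad |\lambda_\xi|^2=1+\delta^4|\xi|^4/4 .$$
For small $\delta$, these points are within $\delta^2$ of the sphere and their radial projections are $c_M\delta$-separated. Apply (1.3) to $a_\xi e^{i\lambda_\xi\cdot X}\psi(\delta^2X)$ and substitute $X=(x/\delta,2t/\delta^2)$. We obtain
$$\delta^d\int_{|x|\le1/\delta}\int_0^1|e^{it\Delta}u|^p\,dt\,dx\le C_{M,p}\|a\|_2^p .$$
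Let $\delta\to0$. ∎

## 3. A local multilinear inequality

**Lemma 6.** *Let $2\le k\le n$ and $0<\beta<1/(k-1)$. Put $j(i)=i$ for $i\le k$ and $j(i)=1$ for $k<i\le n$. There is $\kappa=\kappa(n,\beta,k)>0$ with the following property. Let $G_1,\dots,G_k>0$ on $\mathbb R^n$ satisfy*
$$\partial_iG_{j(i)}=\operatorname{div}J_i+E_i,\qquad |J_i|\le\kappa G_{j(i)},\quad|E_i|\le KG_{j(i)}\qquad(1\le i\le n),$$
*where all functions are smooth and bounded with all their derivatives. Then, pointwise,*
$$e^{\Delta}\prod_jG_j^\beta\le C_K\prod_j(e^{\Delta}G_j)^\beta .$$

*Proof.* Evolve all the functions by the heat flow. This preserves the hypotheses. Put
$$U_i=\frac{J_i}{\kappa G_{j(i)}},\qquad\Psi=\beta\sum_j\log G_j-\kappa\sum_i|U_i|^2,$$
$$a^2=\sum_j|\nabla\log G_j|^2,\qquad b^2=\sum_i|\nabla U_i|^2 .$$
Since $|U_i|\le1$, the function $e^\Psi$ is comparable to $\prod G_j^\beta$. For $\mathcal L=\partial_t-\Delta$ we have $\mathcal L\log G_j=|\nabla\log G_j|^2$ and $\mathcal LU_i=2(\nabla\log G_{j(i)}\cdot\nabla)U_i$. Hence
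$$\mathcal L\Psi\ge\beta a^2+2\kappa b^2-C\kappa ab .$$

The hypothesis gives $|\partial_i\log G_{j(i)}|\le C\kappa(a+b)+K$. Apply Cauchy–Schwarz to the other $k-1$ terms of $\sum_j\partial_i\log G_j$. This gives
$$|\nabla\Psi|\le\beta\sqrt{k-1}\,a+C\kappa(a+b)+CK .$$
Since $\beta^2(k-1)<\beta$, Young's inequality yields
$$\mathcal L\Psi-|\nabla\Psi|^2\ge(c-C\kappa)a^2+(\kappa-C\kappa^2)b^2-CK^2\ge-CK^2$$
for small $\kappa$. Thus $e^{\Psi+CK^2t}$ is a bounded supersolution of the heat equation for $0\le t\le1$. The comparison principle finishes the proof. ∎

**Local averages.** Given an invertible matrix $T$ and $R>0$, we use coordinates $x=RTy$. Let $Q=RT(B(0,1))$. Let $W$ be the probability density on $x$-space proportional to $(1+|y|^2)^{-n}$. Write
$$\operatorname{Av}_x(G)=\frac1{|Q|}\int_{x+Q}G,\qquad\langle G\rangle=G*W .$$
Then $\operatorname{Av}_x(G)\lesssim\langle G\rangle(x)$ for $G\ge0$, and $\int\operatorname{Av}_x(G)\,dx=\int G$. We use three standard facts.

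* **(W1)** For a positive measure $\pi$, $\ W*\pi\lesssim W\int(1+|y|)^{2n}d\pi$.
* **(W2)** If the spectra of the $F_\alpha$, enlarged by $R^{-1}T^{-\top}B(0,1)$, have bounded overlap, then $\langle|\sum F_\alpha|^2\rangle\lesssim\sum\langle|F_\alpha|^2\rangle$. This follows from Plancherel's theorem, since $W$ is comparable to $W*|\psi|^2$ in the $y$ coordinates.
* **(W3)** A Fourier multiplier whose derivatives up to order $n$ in the variable $\xi=RT^\top\lambda$ are bounded is bounded on $L^2(W)$, and on $L^2$ of every translate of $W$. Indeed, multiplication by such a function is bounded on $H^{-n}$.

**Lemma 7.** *Let $2\le k\le n$, $0<s<k/(k-1)$ and $D\ge1$. Let $\epsilon>0$ be small in terms of these parameters, and let $K\ge1$. Let $T$ be a matrix whose first $k$ columns are unit vectors $v_1,\dots,v_k$. Suppose that $0<h\le1$, $\|T^{-1}\|\le D/h$ and $R\ge1/(\epsilon h^2)$.*

*Let $F_j=(F_{j,\alpha})_\alpha$, $1\le j\le k$, be finite families of Schwartz functions, with $|F_j|^2=\sum_\alpha|F_{j,\alpha}|^2$. Assume:*

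1. *On the spectrum of $F_{j,\alpha}$ we have $|\lambda-v_j|\le2\epsilon h$ and $\big||\lambda|^2-1\big|\le K/R$.*
2. *For each $\alpha$ and each $i>k$ there is $u_{i,\alpha}$ with $|u_{i,\alpha}-e_i|\le D\epsilon$ such that $|Tu_{i,\alpha}\cdot\lambda|\le K/R$ on the spectrum of $F_{1,\alpha}$.*

*Then, with a constant depending only on $n,k,s,D,\epsilon,K$,*
$$\operatorname{Av}_x\Big(\prod_j|F_j|^{2s/k}\Big)\lesssim\prod_j\langle|F_j|^2\rangle(x)^{s/k}.$$

*Proof.* Put $r=\epsilon h$ and $\mathcal D=R(\Delta+1)$. Fix $F=F_{j,\alpha}$. On its spectrum, the symbol of $\mathcal D$ agrees with
$$\chi_1\big(R(1-|\lambda|^2)\big)\,\chi_2\big((\lambda-v_j)/r\big)$$
for suitable $\chi_1,\chi_2\in C_c^\infty$. This symbol has bounded $\xi$-derivatives. Indeed, on its support $\nabla_\xi(R|\lambda|^2)=2T^{-1}\lambda=2e_j+O(D\epsilon)$, the Hessian of $R|\lambda|^2$ is $O(D^2\epsilon)$, and $\nabla_\xi(\lambda/r)=O(D)$.

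By (W3), $\langle|\mathcal DF|^2\rangle\le M^2\langle|F|^2\rangle$ for a constant $M$. The same holds for the iterates $\mathcal D^lF$. So $F^{(l)}=(\mathcal D/2M)^lF$ satisfies
$$\sum_{l\ge0}\langle|F^{(l)}|^2\rangle\le2\langle|F|^2\rangle.\tag{3.1}$$

Let $w(x)=r^n(1+r^2|x|^2)^{-2n}$ and $G=w*\sum_l|F^{(l)}|^2$. The series converges uniformly with all derivatives, by (3.1) and the compactness of the spectrum. Since the spectrum lies in $B(v_j,2r)$,
$$|F^{(l)}|^2+r^{-2}|(\nabla-iv_j)F^{(l)}|^2\le C_n\,w*|F^{(l)}|^2,\qquad\text{and also}\quad w*w\le C_nw.\tag{3.2}$$
In particular $|F|^2\lesssim G$. Now use the identity
$$v_j\cdot\nabla|F|^2=-\operatorname{div}\operatorname{Im}\big(\bar F(\nabla-iv_j)F\big)+R^{-1}\operatorname{Im}(\bar F\,\mathcal DF).$$
Apply it to each $F^{(l)}$, sum over $l$, and convolve with $w$. By (3.2) and Cauchy–Schwarz,
$$v_j\cdot\nabla G=\operatorname{div}J+E,\qquad|J|\le C_nrG,\quad|E|\le2MG/R .$$
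In the $y$ coordinates this reads
$$\partial_{y_j}G=\operatorname{div}_y(T^{-1}J)+RE,\qquad|T^{-1}J|\le C_nD\epsilon\,G,\quad |RE|\le 2MG.\tag{3.3}$$

If $j=1$, we modify $G$. For each $i>k$, convolve it with the measure $(1+t^2)^{-n-1}dt$ on the line $y=tu_{i,\alpha}$. This preserves (3.3). It also preserves $|F|^2\lesssim G$, because $F$ has frequencies in $[-K,K]$ along these lines. The new $G$ satisfies $|u_{i,\alpha}\cdot\nabla_yG|\le C_nG$, so
$$\partial_{y_i}G=\operatorname{div}_y\big((e_i-u_{i,\alpha})G\big)+O(G)\qquad(i>k).$$

Let $G_j$ be the sum over $\alpha$ of these functions. It is positive unless $F_j\equiv0$. For small $\epsilon$, Lemma 6 applies in the $y$ coordinates with $\beta=s/k$, and gives
$$\operatorname{Av}_x\Big(\prod_j|F_j|^{2\beta}\Big)\lesssim\prod_j(e^{\Delta_y}G_j)^\beta .$$
Since $|y|\le Dr|x|$, all the kernels used have bounded moments of order $2n$ in $y$. By (W1) and (3.1), $e^{\Delta_y}G_j\lesssim\langle|F_j|^2\rangle$. ∎

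## 4. Set-up for the proof of Theorem 1

The case $p=2$ is Plancherel's theorem. Put $d=n-1$ and $q=p/2$, so that $1<q<\frac d{d-1}\le2$. Let $q'$ be the dual exponent, so that $q'>d$.

We use induction on $n$. For $n=2$ and $2\le p\le4$, inequality (1.3) is the classical consequence of Córdoba–Fefferman biorthogonality and interpolation; see [D]. The range of $p$ shrinks as $n$ grows. So we may assume that (1.3) holds for our $p$ in dimension $n-1$.

Split $\Lambda$ into $O_K(1)$ subsets and change $\delta$. It then suffices to treat $10\delta$-separated sets $\Lambda$ and spectra in $\Theta_\delta(\zeta)$, with $\delta$ small. Let $A\in[1,\infty)$ be the best constant in (1.3) for a given such pair $(\Lambda,\delta)$.

**Suppose that $A\to\infty$ along a sequence of pairs.** The symbol $o(1)$ refers to this sequence, with the auxiliary parameters $l_0,\eta,m$ introduced below held fixed. Implicit constants do not depend on these parameters unless a subscript says so.

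For a family $(f_\zeta)$ and $E\subset\Lambda$, define
$$f_E=\sum_{\zeta\in E}f_\zeta,\qquad\mu(E)=A^2\sum_{\zeta\in E}\|f_\zeta\|_p^2 .$$
We call $\mu(E)$ the *mass* of $E$. By the definition of $A$,
$$\|f_E\|_p^2\le\mu(E).\tag{4.1}$$

**Lemma 8.** *If $\mu(E)\le1$ and $E$ lies within $O(\delta)$ of a hyperplane through the origin, then $\|f_E\|_p\lesssim1/A$.*

*Proof.* Let the hyperplane be $\{\lambda_n=0\}$ and write $\zeta=(\zeta',\zeta_n)$. For fixed $x_n$, the spectrum of $f_\zeta(\cdot,x_n)$ lies in $\Theta_{C\delta}(\zeta'/|\zeta'|)\subset\mathbb R^{n-1}$. The points $\zeta'/|\zeta'|$ split into $O(1)$ families that are $\delta$-separated. Apply (1.3) in dimension $n-1$, and then Minkowski's inequality in $x_n$. ∎

**Exponents.** Choose $1<q_1<\min(q,\frac nd)$ and $q<q_2<\frac d{d-1}$, and define $\vartheta\in(0,1)$ by $\frac1q=\frac{1-\vartheta}{q_1}+\frac\vartheta{q_2}$. We can do this so that there is a number $b$ with
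$$\vartheta/d<b<1/q'.\tag{4.2}$$
If $q\le n/d$, take $q_1$ near $q$. Otherwise take $q_1$ near $\frac nd$ and $q_2$ near $\frac d{d-1}$. Then $\vartheta/d$ is near $\frac{d+1}{q'}-1$, which is less than $1/q'$ because $q'>d$.

Fix $D=D(n)$ large. Then fix $\epsilon=\epsilon(n,p)$ small, so that Lemma 7 applies with $(k,s)=(n,q_1)$, with $(d,q_2)$, and with $(k,q)$ for $2\le k\le d$.

**Frames.** A *$k$-frame* is a linearly independent tuple $v_1,\dots,v_k\in S^{n-1}$. Its *height* $h\in(0,1]$ is the least singular value of the matrix $(v_1,\dots,v_k)$. Its *caps* are the disjoint sets
$$\tau_j=\{\zeta\in\Lambda:|\zeta-v_j|\le\epsilon h\},\qquad\tau=\tau_1\cup\dots\cup\tau_k .$$
For $E,E_1,\dots,E_k\subset\tau$ put
$$\mathcal N(E_1,\dots,E_k)=\Big\|\min_j|f_{E_j\cap\tau_j}|\Big\|_p,\qquad\mathcal N(E)=\mathcal N(E,\dots,E).$$
This quantity is subadditive under disjoint unions in each argument.

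Let $\Phi_k\le1$ be the supremum of $\mathcal N(\tau)$ over all $k$-frames, of any height, and all families with $\mu(\tau)\le1$. By homogeneity,
$$\mathcal N(E)\le\Phi_k\,\mu(E)^{1/2}.\tag{4.3}$$
The sphere is covered by $O(1)$ balls of radius $\epsilon$, so the definition of $A$ gives $\Phi_1\gtrsim1$. Theorem 1 therefore follows from two propositions.

**Proposition A.** $\Phi_n\to0$.

**Proposition B.** *If $1\le k<n$ and $\Phi_{k+1}\to0$, then $\Phi_k\to0$.*

Both are proved by contradiction, and both start in the same way. Pass to a subsequence with $\Phi_k\to\Phi>0$. Choose frames and families with
$$\mu(\tau)=1,\qquad\mathcal N(\tau)\to\Phi .$$
Eventually $\delta\le\epsilon h$. Otherwise each cap has at most one point, and $\mathcal N(\tau)\le1/A$.

Let $v_{k+1},\dots,v_n$ be an orthonormal basis of the orthogonal complement of the frame, and put
$$T=(v_1,\dots,v_k,hv_{k+1},\dots,hv_n).$$
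Then $\|T\|\le\sqrt n$ and $\|T^{-1}\|=1/h$.

**Lemma 9.** *Let $k\ge2$ and let $X,Y,Z\subset\tau$ be disjoint. Call a tuple in $\{X,Y,Z\}^k$ mixed if it is neither $(X,\dots,X)$ nor $(Y,\dots,Y)$. Then*
$$\mathcal N(X\cup Y\cup Z)\le\big(\mathcal N(X)^p+\mathcal N(Y)^p\big)^{1/p}+3\sum_{\rm mixed}\mathcal N(E_1,\dots,E_k).$$

*Proof.* Fix a point. Let $M=\min_j|f_{(X\cup Y\cup Z)\cap\tau_j}|$, and let $z$ be the largest of the minima belonging to mixed tuples.

Suppose $M>3z$. For each $j$, the largest of the three parts exceeds $z$. So the tuple of largest parts is not mixed; say it is $(X,\dots,X)$. Changing any one entry makes it mixed. Hence all the $Y$ and $Z$ parts are at most $z$, and $M\le\min_j|f_{X\cap\tau_j}|+2z$.

In every case, therefore, $M\le\max(\min_j|f_{X\cap\tau_j}|,\min_j|f_{Y\cap\tau_j}|)+3z$. Take $L^p$ norms. ∎

## 5. Proof of Proposition A

### 5.1. Cells and slabs

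Here $k=n$. Let $R_0=1/(\epsilon h^2)$. Consider the scales $R=2^iR_0$, $i\ge0$, up to the first one, $R_1$, that is at least $\sqrt n/(\delta h)$. At all these scales $\delta^2\lesssim1/R$, so hypothesis 1 of Lemma 7 holds for $f_E$ when $E\subset\tau_j$.

Define a symmetric convex body and its support function by
$$\mathcal B=R^{-1}T^{-\top}[-1,1]^n+[-\delta,\delta]^n,\qquad\|\omega\|_R=R^{-1}|T^{-1}\omega|_1+\delta|\omega|_1 .$$
In each $\tau_j$ choose a maximal set of centres whose pairwise differences lie outside $\mathcal B$. Partition $\tau_j$ into *cells* $\theta\subset\zeta_\theta+\mathcal B$, one for each centre $\zeta_\theta$. The spectrum of $f_\theta$ lies in $\zeta_\theta+2\mathcal B$. By volume packing, the sets $\zeta_\theta+3\mathcal B$ have bounded overlap. For a union of cells $E$, (W2) gives
$$\langle|f_E|^2\rangle(x)\lesssim\nu_x(E):=\sum_{\theta\subset E}\langle|f_\theta|^2\rangle(x).\tag{5.1}$$

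For $\omega\ne0$, the *slab* $\Sigma(\omega)$ is the union of the cells with $|\omega\cdot\zeta_\theta|\le3\|\omega\|_R$. Thus
$$\{\zeta\in\tau:|\omega\cdot\zeta|\le2\|\omega\|_R\}\subset\Sigma(\omega)\subset\{\zeta\in\tau:|\omega\cdot\zeta|\le4\|\omega\|_R\}.$$
Call it *thin* if $R^{-1}|T^{-1}\omega|_1\le\delta|\omega|_1$, and *thick* otherwise. Lemma 8 applies to subsets of thin slabs. At scale $R_1$ all slabs are thin.

**Lemma 10.** *At scale $R_0$, the set $\tau$ is covered by $O(1)$ slabs. Each slab at scale $R/2$ is covered by $O(1)$ slabs at scale $R$.*

*Proof.* We first show that $\{\zeta\in\tau_j:|\omega\cdot\zeta|\le8n\|\omega\|_R\}$ is covered by $O(1)$ slabs. Given such a $\zeta$, let $t$ be the integer multiple of $\|\omega\|_R$ nearest to $(\omega\cdot\zeta)/(v_j\cdot\zeta)$. Then $|t|\le C_n\|\omega\|_R$, so there are $O(1)$ possible values of $t$. Since $\|v_j\|_R\le C_n\epsilon$,
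$$|(\omega-tv_j)\cdot\zeta|\le\|\omega\|_R\le2\|\omega-tv_j\|_R .$$
Hence $\zeta\in\Sigma(\omega-tv_j)$.

The second assertion now follows from $\|\omega\|_{R/2}\le2\|\omega\|_R$.

For the first, let $M$ be the norm of $T^{-1}$ on $v_j^\perp$. Then $M\ge n^{-1/2}$. Since $T^{-1}v_j=e_j$, also $1/h\le M+1\le(1+\sqrt n)M$. A unit vector $\omega\perp v_j$ attaining $M$ therefore satisfies $|\omega\cdot\zeta|\le\epsilon h\le(1+\sqrt n)\|\omega\|_{R_0}$ on $\tau_j$. ∎

### 5.2. Two estimates

A union of cells is *$m$-light* if its intersection with every slab has mass at most $m$. Light sets have small square functions.

**Lemma 11.** *If $E$ is $m$-light, then $\|\nu_x(E)\|_{L^q_x}\lesssim m^b+A^{-2}$.*

*Proof.* Ignore cells of mass zero, and write
$$|f_\theta|^2=\sum_{\zeta\in\theta}|f_\zeta|^2+\mu(\theta)g_\theta .$$
The diagonal terms have total $L^q$ norm at most $A^{-2}$. By (4.1), $\|g_\theta\|_q\le2$.

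A frequency of $g_\theta$ has the form $\omega=\lambda-\lambda'$, where $\lambda,\lambda'\in\zeta_\theta+2\mathcal B$ come from distinct points of $\Lambda$. So $|\omega|\ge8\delta$, and
$$\big|\omega\cdot\tfrac{\lambda+\lambda'}2\big|=\tfrac12\big||\lambda|^2-|\lambda'|^2\big|\le2\delta^2\le\|\omega\|_R .$$
Hence $\omega$ lies in $\Gamma_\theta=\{\omega:|\omega\cdot\zeta_\theta|\le3\|\omega\|_R\}$.

The norm $\|\cdot\|_R$ is a maximum of $4^n$ linear forms. So the complement of $\Gamma_\theta$ is the disjoint union of two intersections of $4^n$ half-spaces. By M. Riesz's theorem, the Fourier projections $P_\theta$ onto $\Gamma_\theta$ are uniformly bounded on $L^s$ for each $1<s<\infty$.

Consequently the operator
$$(\varphi_\theta)_{\theta\subset E}\mapsto\sum_{\theta\subset E}\mu(\theta)P_\theta\varphi_\theta$$
has norm $O_s(1)$ from $L^s(d\mu\,dx)$ to $L^s(dx)$. For $s=2$ its norm is at most $m^{1/2}$. This follows from Plancherel and Cauchy–Schwarz, because for $\omega\neq0$
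$$\sum_{\theta\subset E}\mu(\theta)1_{\Gamma_\theta}(\omega)=\mu(E\cap\Sigma(\omega))\le m .$$
Interpolate with $s$ close to $1$. Since $b<1/q'$, the norm at $s=q$ is $O(m^b)$. Apply this to $g_\theta=P_\theta g_\theta$, and then convolve with $W$. ∎

The second estimate limits how much the overlap can exceed the square functions.

**Lemma 12.** *Let $E_j\subset\tau_j$ be unions of cells. Put $\mathfrak m=\min_j|f_{E_j}|^2$, $g_j(x)=\nu_x(E_j)$ and $g=\max_jg_j$. Then*
$$\operatorname{Av}_x(\mathfrak m^{q_1})^{1/q_1}\lesssim\prod_jg_j(x)^{1/n}.\tag{5.2}$$
*If one of the $E_j$ is covered by $P$ thick slabs, then also*
$$\operatorname{Av}_x(\mathfrak m^{q_2})^{1/q_2}\lesssim P^{1/d}g(x).\tag{5.3}$$

*Proof.* Inequality (5.2) is Lemma 7 with $k=n$, together with (5.1).

For (5.3), suppose the covered set is $E_1$. Partition it into at most $P$ nonempty unions of cells $E_{1,\alpha}$, each inside a thick slab $\Sigma(Tu_\alpha)$ with $|u_\alpha|_1=1$. Thickness gives $\|Tu_\alpha\|_R\le2/R$. So $|Tu_\alpha\cdot\lambda|\le10/R$ on $E_{1,\alpha}$ and on the spectrum of $f_{E_{1,\alpha}}$.

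Let $t=\sum_{i\ne1}|(u_\alpha)_i|$. Evaluating at a point of $E_{1,\alpha}$ gives $\frac12(1-t)-t\le10\epsilon$, so $t\ge\frac14$. Thus $|(u_\alpha)_i|\ge\frac1{4n}$ for some $i\ne1$.

Divide the $u_\alpha$ into $O(1)$ classes of diameter at most $\epsilon$. For a class $c$, choose a member $u$ and an index $i(c)\ne1$ as above. Let $S$ be the identity matrix with column $i(c)$ replaced by $u$. Then $\|S\|,\|S^{-1}\|\le C_n$, and $|S^{-1}u_\alpha-e_{i(c)}|\le C_n\epsilon$ throughout the class.

Apply Lemma 7 with $k=d$, the matrix $TS$ (with column $i(c)$ moved last) and the scale $C_nR$. The first factor is $F_c=(f_{E_{1,\alpha}})_{\alpha\in c}$, and the others are the $f_{E_j}$ with $j\ne1,i(c)$. The new ellipsoid contains $Q$ and has comparable volume, and the new weight is comparable to $W$. By (5.1),
$$\operatorname{Av}_x\Big(\Big(|F_c|^2\prod_{j\ne1,i(c)}|f_{E_j}|^2\Big)^{q_2/d}\Big)\lesssim g(x)^{q_2}.$$
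Finally $|f_{E_1}|^2\le P\sum_c|F_c|^2$, so $\mathfrak m^d\le P\sum_c|F_c|^2\prod_{j\ne1,i(c)}|f_{E_j}|^2$. This proves (5.3). ∎

### 5.3. Choosing the scale and splitting

Fix a large integer $l_0$. Call a scale *concentrated* if some union of at most $2^{l_0}$ slabs at that scale has mass at least $\frac12$. By Lemma 10, $R_0$ is concentrated.

Far enough along the sequence, $R_1$ is not concentrated. Otherwise Lemma 8 lets us delete half the mass at cost $o(1)$, and (4.3) gives $\Phi\le2^{-1/2}\Phi$. So we can choose a scale $R$ such that $R/2$ is concentrated and $R$ is not. We work at this scale.

Put $L=l_0+C_0$, where $C_0$ is a large constant. Repeatedly remove from what remains of $\tau$ its heaviest intersection with a slab. Stop when the remainder, called $\Lambda_L$, is $2^{-L}$-light. The removed pieces have nonincreasing masses greater than $2^{-L}$, so there are at most $2^L$ of them.

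Discard the pieces that came from thin slabs. By Lemma 8, this changes $\mathcal N(\tau)$ by $o(1)$. For $0\le l<L$, let $\Lambda_l$ be the union of the remaining pieces with mass in $(2^{-l-1},2^{-l}]$. By construction:

* $\Lambda_l$ is $2^{-l}$-light for $0\le l\le L$;
* $\Lambda_l$ is covered by $2^{l+1}$ thick slabs for $l<L$.

Put
$$X=\bigcup_{l<l_0}\Lambda_l,\qquad Y=\Lambda_L,\qquad Z=\bigcup_{l_0\le l<L}\Lambda_l .$$
The set $X$ has at most $2^{l_0}$ pieces and $R$ is not concentrated, so $\mu(X)<\frac12$. Since $R/2$ is concentrated, Lemma 10 gives $O(2^{l_0})$ slabs at scale $R$ that cover mass at least $\frac12$. Hence $\mu(Y)\le\frac12+C2^{l_0-L}\le\frac34$. By (4.3),
$$\mathcal N(X)^p+\mathcal N(Y)^p\le(3/4)^{q-1}\Phi_n^p.\tag{5.4}$$

It remains to bound the mixed terms. Take $E_j=\Lambda_{l_j}\cap\tau_j$, put $l_-=\min l_j$ and $l_+=\max l_j$, and suppose $l_-<L$. Once $A^2\ge2^L$, Lemma 11 gives $\|g_j\|_q\lesssim2^{-bl_j}$. Let $g_+$ be a function $g_j$ with $l_j=l_+$, and put $\gamma=(1-\vartheta)/n$. Lemma 12 with $P=2^{l_-+1}$ and Hölder's inequality give
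$$\operatorname{Av}_x(\mathfrak m^q)^{1/q}\lesssim2^{\vartheta l_-/d}\,g_+(x)^\gamma g(x)^{1-\gamma}.$$
Take $L^q$ norms in $x$ and use (4.2):
$$\mathcal N(\Lambda_{l_1},\dots,\Lambda_{l_n})^2=\|\mathfrak m\|_q\lesssim2^{-(b-\vartheta/d)l_-}\,2^{-b\gamma(l_+-l_-)}\le2^{-2cl_+}$$
for some $c=c(n,p)>0$.

Every mixed tuple in $\{X,Y,Z\}^n$ expands into tuples of layers with $l_-<L$ and $l_+\ge l_0$. Lemma 9 and (5.4) therefore give, in the limit,
$$\Phi\le(3/4)^{(q-1)/p}\,\Phi+C\sum_{l\ge l_0}(l+1)^n2^{-cl}.$$
For large $l_0$ this contradicts $\Phi>0$. ∎

## 6. Proof of Proposition B

### 6.1. Cells and flats

Now $1\le k<n$. Consider the scales $\sigma=2^{-i}\epsilon h\ge\delta$, $i\ge0$, and put $R=1/(\sigma h)$. Then $R\ge1/(\epsilon h^2)$ and $\delta^2\le1/R$.

The *cells* are now the nonempty intersections of the caps with the half-open cubes of the grid $\sigma\mathbb Z^n$. Choose a point $\zeta_\theta$ in each cell $\theta$. Define $\nu_x$ as in (5.1). That inequality still holds, because $\|R^{-1}T^{-\top}\|=\sigma$. By (4.1),
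$$\|\nu_x(E)\|_{L^q_x}\le\mu(E).\tag{6.1}$$

Take cells $\theta_j\subset\tau_j$ for $1\le j\le k$. The points $\zeta_{\theta_j}$ form a frame of height at least $h/2$. Let $V$ be their span. The *flat* $\Pi(\theta_1,\dots,\theta_k)$ is the union of all cells $\theta$ with
$$\operatorname{dist}(\zeta_\theta,V)\le3\sqrt n\,\sigma/\epsilon .$$
We need two properties of flats.

**(F1)** *If $\theta_{k+1}$ is a cell outside $\Pi(\theta_1,\dots,\theta_k)$, then $\theta_1,\dots,\theta_{k+1}$ lie in the respective caps of a $(k+1)$-frame.*

Write $\zeta_{\theta_{k+1}}=\sum_{j\le k}c_j\zeta_{\theta_j}+u$ with $u\perp V$. This point is within $2\epsilon h$ of some $\zeta_{\theta_j}$, so $|c|\le2$ and $|u|\le h/2$. For $t\in\mathbb R^k$ and $t_0\in\mathbb R$,
$$\Big|\sum_jt_j\zeta_{\theta_j}+t_0\zeta_{\theta_{k+1}}\Big|^2\ge|u|^2\big(|t+t_0c|^2+t_0^2\big)\ge\tfrac19|u|^2\big(|t|^2+t_0^2\big).$$
So the $k+1$ points form a frame of height at least $|u|/3\ge\sqrt n\,\sigma/\epsilon$. The cells have diameter at most $\sqrt n\,\sigma$, which proves (F1).

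**(F2)** *If $E_j\subset\tau_j$ are unions of cells and one of them lies in a flat, then*
$$\operatorname{Av}_x\big(\min_j|f_{E_j}|^p\big)\lesssim\prod_j\nu_x(E_j)^{q/k}.$$

Suppose first that $k\ge2$. For $i>k$, let $\omega_i$ be the projection of $v_i$ onto $V^\perp$. Since $|v_i\cdot\zeta_{\theta_j}|\le\epsilon h$, we have $|\omega_i-v_i|\le2\sqrt n\,\epsilon$. So $u_i=hT^{-1}\omega_i$ satisfies $|u_i-e_i|\le2\sqrt n\,\epsilon$. On the spectrum of the factor that lies in the flat, $|Tu_i\cdot\lambda|\lesssim h\sigma=1/R$. Lemma 7, after relabelling, and (5.1) give (F2).

If $k=1$, then $T$ is orthogonal and a flat has diameter $O(1/R)$. For a union of cells $E$ in a flat, we then have the stronger bound
$$\sup_{x+Q}|f_E|^2\lesssim\nu_x(E).\tag{6.2}$$

### 6.2. Choosing the scale

Put
$$I(\sigma)=\int\prod_j\nu_x(\tau_j)^{q/k}\,dx .$$
This quantity has three properties.

* At $\sigma=\epsilon h$ every flat equals $\tau$. So (F2) gives $I(\epsilon h)\gtrsim\mathcal N(\tau)^p$.
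* At the smallest scale each cell has $O(1)$ points, so $I(\sigma)\lesssim A^{-p}$.
* We have $I(\sigma/2)\gtrsim I(\sigma)$. Indeed, each cell splits into at most $2^n$ cells, and the weight at scale $R$ is at most $2^n$ times the weight at scale $2R$.

Fix any sufficiently small $\eta>0$. Far enough along the sequence, we can choose $\sigma$ with
$$c\eta\le I(\sigma)\le\eta.\tag{6.3}$$
We work at this scale.

### 6.3. Near each point, only one flat matters

Choose a cell $\theta$ with probability $\mu(\theta)$, and independently a point $z$ with density $W$. Put
$$w(x)=\frac{|f_\theta(x-z)|^2}{\mu(\theta)},\qquad H(x)=\big(\mathbb E\,w(x)^q\big)^{1/q}.$$
By (4.1), $\|H\|_q\le1$. By Hölder's inequality,
$$\nu_x(E)=\mathbb E\big[1_{\theta\subset E}\,w(x)\big]\le\mu(E)^{1/q'}H(x).\tag{6.4}$$

For each $x$, let $\Pi_x$ be a flat minimizing $\nu_x(\tau\setminus\Pi_x)$, and put
$$\varrho(x)=\min\big(\nu_x(\tau_1),\dots,\nu_x(\tau_k),\ \nu_x(\tau\setminus\Pi_x)\big).$$

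**Lemma 13.** $\|\varrho\|_q=o(1)$.

*Proof.* Take $k+1$ independent copies $(\theta_i,z_i,w_i)$. Let $\mathcal E$ be the event that $\theta_j\subset\tau_j$ for all $j\le k$ and that $\theta_{k+1}$ lies outside $\Pi(\theta_1,\dots,\theta_k)$. Define $H_*$ by $H_*^q=\mathbb E[1_{\mathcal E}\min_iw_i^q]$.

Translation preserves spectra and $L^p$ norms. So on $\mathcal E$, property (F1) and the definition of $\Phi_{k+1}$ give $\int\min_iw_i^q\,dx\le(k+1)^q\Phi_{k+1}^p$. Hence $\|H_*\|_q=o(1)$.

By the definition of $\varrho$,
$$\varrho^{k+1}\le\mathbb E\Big[1_{\mathcal E}\prod_iw_i\Big]\le\sum_l\mathbb E\Big[1_{\mathcal E}\,(\min_iw_i)^{q-1}\cdot w_l^{2-q}\prod_{i\ne l}w_i\Big].$$
Apply Hölder's inequality with exponents $q'$ and $q$, then independence, and then Jensen's inequality, noting that $0<2-q<1$. This gives
$$\varrho^{k+1}\le(k+1)H_*^{q-1}H^{k+2-q}.$$
Therefore $\|\varrho\|_q\lesssim\|H_*\|_q^{(q-1)/(k+1)}=o(1)$. ∎

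### 6.4. Splitting

Fix a small $m>0$. Repeatedly remove from what remains of $\tau$ an intersection with a flat of mass greater than $m$, for as long as one exists. This gives $\tau=X\sqcup Y$, where $X$ is covered by at most $1/m$ flats and $Y$ meets every flat in mass at most $m$.

Let each $E_j$ be either $X\cap\tau_j$ or $Y\cap\tau_j$. We prove two bounds.

*Suppose that some $E_j$ is $Y\cap\tau_j$.* By (6.4), $\nu_x(Y\cap\Pi_x)\le m^{1/q'}H$. So $\min_j\nu_x(E_j)\le\varrho+m^{1/q'}H$. All the other factors are at most $H$. With $\alpha=(q-1)/k$, Hölder's inequality and Lemma 13 give
$$\int\prod_j\nu_x(E_j)^{q/k}\,dx\lesssim m^\alpha+o(1).\tag{6.5}$$

*Suppose that some $E_j$ is $X\cap\tau_j$.* For fixed $x$, split this set into its intersection with $\Pi_x$ and at most $1/m$ further unions of cells, each lying in a flat and disjoint from $\Pi_x$. Apply (F2) to each part. For each of the further parts, the smallest of the $k$ values of $\nu_x$ in (F2) is at most $\varrho(x)$. Hence
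$$\operatorname{Av}_x\big(\min_j|f_{E_j}|^p\big)\le C\prod_j\nu_x(E_j)^{q/k}+C_m\,\varrho^{q/k}H^{q-q/k}.$$
The first constant does not depend on $m$. Integrating and using Lemma 13,
$$\mathcal N(E_1,\dots,E_k)^p\le C\int\prod_j\nu_x(E_j)^{q/k}\,dx+o(1).\tag{6.6}$$

For $k\ge2$, both (6.5) and (6.6) apply to every mixed tuple in $\{X,Y\}^k$. Lemma 9 with $Z=\emptyset$ gives
$$\mathcal N(\tau)\le\big(\mathcal N(X)^p+\mathcal N(Y)^p\big)^{1/p}+Cm^{\alpha/p}+o(1).\tag{6.7}$$

Inequality (6.7) also holds for $k=1$. In that case use $|f_\tau|\le\max(|f_X|,|f_Y|)+\min(|f_X|,|f_Y|)$. Splitting $X$ as above and using (6.2) and (5.1), we get
$$\operatorname{Av}_x\big(\min(|f_X|,|f_Y|)^p\big)\le CH^{q-1}\nu_x(Y)+C_m\varrho^q .$$
Since $\nu_x(Y)\le\varrho+m^{1/q'}H$, the integral of the right side is $O(m^{1/q'})+o(1)$. So (6.7) holds, with $\alpha$ replaced by $1/q'$.

### 6.5. Conclusion

By (6.6) and (6.3),
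$$\mathcal N(X)^p\le C\eta+o(1).$$
Next expand $I(\sigma)$ using $\nu_x(\tau_j)=\nu_x(X\cap\tau_j)+\nu_x(Y\cap\tau_j)$. By (6.3), (6.1) and (6.5),
$$\eta\lesssim\mu(X)^q+m^\alpha+o(1).$$
If $m$ is small in terms of $\eta$, then eventually $\mu(X)\ge c\eta^{1/q}$. By (4.3),
$$\mathcal N(Y)^p\le\Phi_k^p\,(1-c\eta^{1/q}).$$

Insert these two bounds in (6.7). Pass to the limit along the sequence, and then let $m\to0$. We obtain
$$\Phi^p\le C\eta+\Phi^p(1-c\eta^{1/q}),\qquad\text{so}\qquad\Phi^p\lesssim\eta^{1-1/q}.$$
Since $\eta$ can be arbitrarily small and $q>1$, this contradicts $\Phi>0$. Proposition B follows, and with it Theorem 1. ∎
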